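\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\db}{\bar\partial}

\title[Noether's theorem on arbitrary Riemann surfaces]{Hankel forms and Max Noether's theorem on arbitrary Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Max Noether's theorem to all Riemann surfaces. Once removable polar sets are filled in, the products of square integrable holomorphic $1$-forms span a dense subspace of the integrable holomorphic quadratic differentials. The only exceptions are parabolic two-sheeted covers of the sphere, where they span the even part. The proof rests on a family of Szeg\H o kernels whose products are square integrable at infinity. As an application, we obtain a weak factorization of quadratic differentials, with a constant independent of the genus, on surfaces with lower bounds for the injectivity radius and the spectral gap.
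\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to determine the closed span of the products of abelian differentials on an arbitrary Riemann surface.

Given a connected Riemann surface $X$, let $L^2$ be the space of $1$-forms with $\|\omega\|^2=\int_X\omega\wedge*\bar\omega<\infty$, and let $\Omega=\Omega(X)$ be its subspace of holomorphic forms. Let $Q(X)$ be the space of holomorphic quadratic differentials with $\|q\|_1=\int_X|q|\,|d\bar z\wedge dz|<\infty$. We denote by $\cP(X)$ the closed span in $Q(X)$ of the products $\alpha\beta$, with $\alpha,\beta\in\Omega$.

If $X$ is compact and not hyperelliptic, Noether's theorem says that $\cP(X)=Q(X)$ (see \cite{ACGH}). On open surfaces there is a second obstruction: a closed polar set, such as a puncture, is removable for $\Omega$ but in general not for $Q$. We say that $X$ is \emph{saturated} if there is no Riemann surface $Y\supsetneq X$ with $Y\setminus X$ polar. By Zorn's lemma and Rad\'o's countability theorem, every $X$ is the complement of a closed polar set in a saturated surface $\widehat X$. Then $\Omega(\widehat X)=\Omega(X)$ and $Q(\widehat X)\subset Q(X)$.

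The \emph{valence} of a nonconstant meromorphic function is the supremum of the number of preimages of a point, counted with multiplicity. A surface is \emph{parabolic} if it has no Green function, which includes the compact case. We call it \emph{hyperelliptic} if it is parabolic and carries a function of valence $2$.

Our main result makes no assumption on the topology or the geometry of $X$.

\begin{thm}\label{thm:main}
Let $X$ be a Riemann surface.
\begin{enumerate}
\item If $\widehat X$ is not hyperelliptic, then $\cP(X)=Q(\widehat X)$.
\item If $\widehat X$ is hyperelliptic, then the sheet interchange extends to an involution $\iota$ of $\widehat X$, and $\cP(X)=\{q\in Q(\widehat X):\iota^*q=q\}$. This is a proper subspace of $Q(\widehat X)$ if the genus, finite or infinite, is at least $3$.
\end{enumerate}
\end{thm}

A bounded Beltrami differential $\mu$ acts on $Q(X)$ by $\langle\mu,q\rangle=\int_X\mu q\,d\bar z\wedge dz$. We write $\|\mu\|_T$ for the norm of this functional, which is the Teichm\"uller norm of the deformation $\mu$. The Hankel form with symbol $\mu$ is
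\[
\Lambda_\mu(\alpha,\beta):=\langle\mu,\alpha\beta\rangle\qquad(\alpha,\beta\in\Omega).
\]
It is the first variation of the Hodge decomposition of $X$ in the direction $\mu$; for compact $X$ this is Rauch's formula for the derivative of the period matrix. So we obtain an infinitesimal Torelli theorem.

\begin{cor}\label{cor:torelli}
If $X$ is saturated and not hyperelliptic, then $\Lambda_\mu=0$ if and only if $\|\mu\|_T=0$.
\end{cor}

The usual proofs of Noether's theorem count dimensions, and this is not possible in infinite genus. We use instead explicit factorizations of differentials into products of Szeg\H o kernels. To state them, let $\pi:\D\to X$ be a universal covering by the unit disc. We identify forms on $X$ with their coefficients on $\D$. Let $H=\Omega^*$, let $\kappa(z)\in H$ be the evaluation at $z\in\D$, and put $[z]=\int_0^z\kappa(w)\,dw$. The derivative $\Theta'(\xi)$ of a holomorphic function on $H$ belongs to $H^*=\Omega$. A meromorphic $1$-form on $X$ is \emph{admissible} if it has finitely many poles and is square integrable outside a compact set.

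\begin{thm}\label{thm:kernel}
Let $X$ be covered by $\D$. There are an entire function $\Theta$ on $H$ with $\Theta(0)=1$, and an antisymmetric holomorphic function $E$ on $\D^2$, with the following properties.
\begin{enumerate}
\item $E$ vanishes exactly where $\pi(a)=\pi(b)$, to first order, and $E(a,b)/(a-b)=1$ on the diagonal.
\item $B_a=\partial_a\partial_z\log E(a,z)\,dz$ is an admissible form on $X$. For each $(0,1)$-form $g\in L^2$ there is a $(1,0)$-form $\mathcal Bg\in L^2$ such that $g+\mathcal Bg$ is closed and $\mathcal Bg(a)=-\frac1{2\pi i}\int g\wedge B_a$ off the support of $g$.
\item The kernels $S_\xi(a,b)=\Theta(\xi+[a]-[b])/E(a,b)$ satisfy
\begin{equation}\label{eq:fay}
\det\bigl(S_\xi(a_i,b_j)\bigr)_{i,j=1}^2=\Theta(\xi)\,\Theta(\xi+[a_1]+[a_2]-[b_1]-[b_2])\,\frac{E(a_1,a_2)E(b_2,b_1)}{\prod_{i,j}E(a_i,b_j)}.
\end{equation}
\item If $\pi(a)\ne\pi(b)$, then $\omega^\xi_{a,b}:=S_\xi(a,z)S_\xi(z,b)\,dz$ is an admissible form on $X$. Namely, with $\xi'=\xi+[a]-[b]$ and $\eta_{a,b}=\int_b^aB_w\,dw$,
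\begin{equation}\label{eq:prod}
E(a,b)\,\omega^\xi_{a,b}=\Theta(\xi')\Theta'(\xi)-\Theta(\xi)\Theta'(\xi')-\Theta(\xi)\Theta(\xi')\,\eta_{a,b}.
\end{equation}
\end{enumerate}
\end{thm}

The form $\eta_{a,b}$ has simple poles at $\pi(a)$ and $\pi(b)$, with residues $1$ and $-1$. We shall test Hankel forms on the two sides of the identity
\begin{equation}\label{eq:swap}
\omega^\xi_{a,b}\,\omega^\xi_{c,d}=\omega^\xi_{a,d}\,\omega^\xi_{c,b}.
\end{equation}

Finally, Theorem \ref{thm:main} gives weak factorizations with norm estimates. The \emph{spectral gap} of a hyperbolic surface is the first positive eigenvalue of the Laplacian if the surface is compact, and the bottom of the spectrum otherwise.

\begin{thm}\label{thm:weak}
Let $X$ be a complete hyperbolic surface. In each of the cases below, every $q\in Q(X)$ can be written as
\[
q=\sum_j\alpha_j\beta_j,\qquad \alpha_j,\beta_j\in\Omega,\qquad \sum_j\|\alpha_j\|\|\beta_j\|\le C\|q\|_1,
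\]
and $\|\Lambda_\mu\|\le\|\mu\|_T\le C\|\Lambda_\mu\|$ for every $\mu$.
\begin{enumerate}
\item $X$ has injectivity radius at least $r>0$ and spectral gap at least $\lambda>0$, and it is either open or of genus at least $g_0$. Here $g_0$ and $C$ depend only on $r$ and $\lambda$.
\item $X$ is a Galois cover of a compact surface and is not hyperelliptic. Here $C$ depends on $X$.
\end{enumerate}
\end{thm}

Case (1) applies, for instance, to congruence covers of a compact Shimura curve. The constants come from a compactness argument and are not explicit.

The extension of the classical theory of curves to open surfaces has a long history; see the survey \cite{Ac}, and \cite{KT} for the behaviour of differentials under quasiconformal deformation. For plane domains Theorem \ref{thm:main} follows quickly from Bers' approximation theorem \cite{Be}, and for the disc Theorem \ref{thm:weak} is contained in the decomposition theorems of \cite{CR}. Period maps for the disc and for finite bordered surfaces are studied in \cite{NS} and \cite{SS}. In infinite genus, Feldman, Kn\"orrer and Trubowitz \cite{FKT} constructed theta functions and proved a global Torelli theorem for a class of parabolic surfaces defined by geometric hypotheses on the handles. McMullen \cite{Mc} compared the Teichm\"uller metric with the metrics induced by the Jacobians of finite covers. We know of no earlier form of Noether's theorem for general surfaces of infinite genus, nor of a lower bound for $\|\Lambda_\mu\|$ like the one in Theorem \ref{thm:weak}(1).

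Several tools are borrowed. Testing a Hankel form on factors of a kernel is familiar from \cite{JPR}. On compact surfaces, \eqref{eq:fay} and \eqref{eq:prod} are due to Fay \cite{Fay}, and the norm of the theta function used below is the one in \cite{Fa}. Our use of the Gauss map of the theta divisor is in the spirit of Andreotti \cite{An}. Lemma \ref{lem:glue} is an analytic continuation argument of the kind used in \cite{LTU}.

Section \ref{sec:pre} collects the potential theory we need, and Section \ref{sec:kernel} contains the proof of Theorem \ref{thm:kernel}. In Section \ref{sec:field} we solve $\db v=\mu$ with good boundary behaviour when $\Lambda_\mu=0$. In Section \ref{sec:main} we integrate $v$ and deduce Theorem \ref{thm:main} and Corollary \ref{cor:torelli}. Theorem \ref{thm:weak} is proved in Section \ref{sec:weak}.

We write $\Phi\lesssim\Psi$ when $\Phi\le C\Psi$ with $C$ independent of the variables under discussion.

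\section{Dirichlet functions on $X$}\label{sec:pre}

For the standard facts recalled in this section, see \cite{AS}, \cite{SN} and \cite{Do}.

\subsection{The orthogonal decomposition}
Let $\cD$ be the space of $f\in W^{1,2}_{\rm loc}$ with $df\in L^2$. Let $\cD_0$ consist of those $f\in\cD$ for which there are $f_n\in C_c^\infty$ with $f_n\to f$ in $L^2_{\rm loc}$ and $df_n\to df$ in $L^2$. The surface is parabolic if and only if $\cD_0=\cD$. The space $\cE=\cE(X)=d\cD_0$ is the closure of $dC_c^\infty$, and
\[
L^2=\cE\oplus*\cE\oplus\Omega\oplus\overline\Omega.
\]
The closed forms in $L^2$ are those orthogonal to $*\cE$.

A $(0,1)$-form $g\in L^2$ equals $\db u$ for some $u\in\cD_0$ if and only if $\int g\wedge\beta=0$ for all $\beta\in\Omega$. In that case $\|\partial u\|=\|g\|$. The solution is unique, up to a constant if $X$ is parabolic.

Let $u\in\cD_0$ be smooth and let $\omega$ be admissible. Assume that the poles of $\omega$ are simple, or that $u$ is holomorphic near them. Stokes' theorem and approximation give
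\begin{equation}\label{eq:res}
\int_X\db u\wedge\omega=-2\pi i\sum\operatorname{Res}(u\omega).
\end{equation}

\subsection{Boundary values}
Let $X$ be non-parabolic, and let $Z$ be Brownian motion on $X$. At the end of its life, $Z$ leaves every compact set. Every continuous $f\in\cD$ has almost surely a finite limit along $Z$, and this limit is almost surely $0$ if and only if $f\in\cD_0$. The Green function $G_x$ satisfies $\min(G_x,1)\in\cD_0$. We normalize it by $G_x(z)\sim-\log|z-x|$.

The next lemma is the probabilistic form of the Lusin--Privalov theorem.

\begin{lem}\label{lem:priv}
Let $X$ be non-parabolic and let $F\not\equiv0$ be meromorphic on a domain $U\subset X$. The event that $Z$ eventually stays in $U$ and $F(Z)\to0$ has probability zero.
\end{lem}

\begin{proof}
We may assume that $F$ is not constant and, by the Markov property, that $Z$ starts in $U$. Until $Z$ leaves $U$, the process $F(Z)$ is a time change of Brownian motion on the sphere. Almost surely the latter avoids $0$ at all positive times and has no limit at infinite time.
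\end{proof}

\begin{lem}\label{lem:ratio}
Let $X$ be any Riemann surface, let $0\ne\alpha\in\Omega$, and let $\eta$ be a $1$-form holomorphic outside a compact set. If $f_1\in\cD_0$ and $f_2\in\cD$ are continuous and $f_1\eta=f_2\alpha$ outside a compact set, then $f_2\in\cD_0$.
\end{lem}

\begin{proof}
We may assume that $X$ is non-parabolic. The path $Z$ eventually stays in one component of the complement of a large compact set. If $\eta\equiv0$ there, then $f_2=0$ there. Otherwise $\alpha/\eta=f_1/f_2\to0$ whenever the limit of $f_2$ is not zero, and Lemma \ref{lem:priv} applies.
\end{proof}

\begin{lem}\label{lem:indep}
If $X$ is non-parabolic, the evaluations at two distinct points are linearly independent on $\Omega$.
\end{lem}

\begin{proof}
Suppose that $c_1\alpha(x_1)+c_2\alpha(x_2)=0$ for all $\alpha\in\Omega$. Let $f$ have compact support, be equal to $c_j/(z-x_j)$ near $x_j$, and be smooth elsewhere. The smooth form $\db f$, computed off the poles, annihilates $\Omega$, so it equals $\db u$ with $u\in\cD_0$. Then $f-u$ is meromorphic and tends to $0$ along $Z$. By Lemma \ref{lem:priv} it vanishes, so $c_1=c_2=0$.
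\end{proof}

\section{Proof of Theorem \ref{thm:kernel}}\label{sec:kernel}

We first normalize the theta function of a compact surface so that it satisfies a bound independent of the genus. Then we pass to the limit.

\subsection{Compact surfaces}
Let $Y$ be compact, with normalized differentials $\omega_j$, period matrix $\tau$, Riemann theta function $\theta$ and prime form $E_Y$. Put $T=\operatorname{Im}\tau$. We identify $\Omega(Y)^*$ with $\C^g$ by means of the $\omega_j$, so that $\|\xi\|^2=\frac12\bar\xi^{\,t}T^{-1}\xi$. The function
\[
e\longmapsto|\theta(e)|\exp\bigl(-\pi(\operatorname{Im}e)^tT^{-1}\operatorname{Im}e\bigr)
\]
is periodic with respect to the period lattice. Choose a point $e$ where it is maximal, and set
\[
\Theta_Y(\xi)=\frac{\theta(e+\xi)}{\theta(e)}\exp\Bigl(\frac\pi2\xi^tT^{-1}\xi+2\pi i(\operatorname{Im}e)^tT^{-1}\xi\Bigr).
\]
Then $\Theta_Y(0)=1$, and the maximality of $e$ gives
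\begin{equation}\label{eq:bound}
|\Theta_Y(\xi)|\le e^{\pi\|\xi\|^2}.
\end{equation}

We replace the prime form by $E_Y(a,b)\exp(\frac\pi2A^tT^{-1}A)$, where $A=(\int_b^a\omega_j)_j$. Fay's trisecant identity \cite[Chapter II]{Fay} is \eqref{eq:fay} for the pair $\theta,E_Y$. It still holds for the modified pair, because the exponential factors on the two sides agree. The mixed logarithmic derivative of the modified prime form is the Schiffer kernel of $Y$. Its principal value operator $\mathcal B_Y$, normalized as in (2), sends $\db u$ to $\partial u$ and annihilates $\overline{\Omega(Y)}$. Thus $\mathcal B_Y$ is a contraction, and $g+\mathcal B_Yg$ is closed for every $g$. In genus zero we take $\Theta_Y=1$ and the usual prime form.

\subsection{Passage to the limit}
Exhaust $X$ by smoothly bounded, relatively compact domains $X_n$, and embed $X_n$ in its double $Y_n$. If $X$ is compact, take $X_n=Y_n=X$. Pulling back the modified prime forms, we get functions $E_n$ that satisfy (1) on bidiscs exhausting $\D^2$. Let $B_n=\partial_a\partial_z\log E_n$.

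If $g$ vanishes on a fixed disc about $a$, then $\mathcal B_{Y_n}g$ is holomorphic there, so $|\mathcal B_{Y_n}g(a)|\lesssim\|g\|$. By duality, the $L^2$ norm of $B_n(a,\cdot)$ outside that disc is bounded, uniformly in $n$ and locally uniformly in $a$. By Montel's theorem and the maximum principle, the holomorphic differences $B_n-B_m$ tend to $0$ locally uniformly along a subsequence. Since
\[
\log\frac{E_n(a,b)}{E_m(a,b)}=-\frac12\int_b^a\!\!\int_b^a(B_n-B_m),
\]
the functions $E_n$ converge to a function $E$ satisfying (1), and each $B_a$ is admissible. Taking for $\mathcal Bg$ a weak cluster point of $1_{X_n}\mathcal B_{Y_n}(1_{X_n}g)$, we obtain (2). Note that $a\mapsto B_a$ is holomorphic, with values in $L^2$ outside a neighbourhood of the pole.

Let $\mathcal H$ be the space of $(0,1)$-forms in $L^2$. Define contractions $j_n:\mathcal H\to\Omega(Y_n)^*$ by $(j_ng)(\omega)=\int_{X_n}g\wedge\omega$. By \eqref{eq:bound}, the entire functions $\Theta_{Y_n}\circ j_n$ are equicontinuous on bounded sets. As $\mathcal H$ is separable, a subsequence converges pointwise to an entire function $\Theta$.

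If $f\in C_c^\infty(X)$, then $j_n\db f=0$ for large $n$. So $\Theta$ descends to $\mathcal H/\overline{\db C_c^\infty}=H$. By the mean value property, integration along a given path is represented by a single compactly supported $g\in\mathcal H$, both on $\Omega(X)$ and on $\Omega(Y_n)$ for all large $n$. Therefore \eqref{eq:fay} passes to the limit.

Finally, put $(a_1,b_1,b_2)=(a,b,z)$ in \eqref{eq:fay} and let $a_2\to z$. Since $\eta_{a,b}=d_z\log(E(z,a)/E(z,b))$, we get \eqref{eq:prod}. Its right-hand side is an admissible form on $X$. \qed

\section{A vector field associated with a vanishing Hankel form}\label{sec:field}

In this section $X$ is covered by $\D$ and is not planar, so it has no function of valence $1$. We fix a smooth bounded $\mu$ with $\Lambda_\mu=0$. For $\alpha\in\Omega$ there is then a smooth $u_\alpha\in\cD_0$ with $\db u_\alpha=\mu\alpha$. In the parabolic case we normalize it to vanish at a fixed point. By elliptic estimates, $\alpha\mapsto u_\alpha(z)$ is a bounded linear functional.

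By a \emph{modification} of $\mu$ we mean $\mu-\db v_0$, where $v_0$ is a smooth $(1,0)$ vector field with compact support. It defines the same functional on $Q(X)$, and $u_\alpha$ is replaced by $u_\alpha-v_0\alpha$.

\begin{prop}\label{prop:field}
Assume one of the following conditions.
\begin{enumerate}
\item[(a)] $X$ has no function of valence $2$.
\item[(b)] $X$ is non-parabolic and has a function $f$ of valence $2$.
\item[(c)] $X$ is parabolic and has a function $f$ of valence $2$ and an involution $\iota$ such that $f\circ\iota=f$, $\iota^*=-1$ on $\Omega$, and $\iota^*\mu=\mu$.
\end{enumerate}
Then, after a modification, $\mu=\db v$ for a smooth vector field $v$ that vanishes on a disc $\Delta$ and satisfies
\begin{equation}\label{eq:goal}
v\eta\in\cD_0\quad\text{for every smooth $(1,0)$-form $\eta\in L^2$ holomorphic off a compact set.}
\end{equation}
\end{prop}

Put $\alpha_\xi=\Theta'(\xi)$, and consider the complex hypersurface
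\[
M=\{\xi\in H:\Theta(\xi)=0,\ \alpha_\xi\ne0\}.
\]
We first prove a weaker statement, in which $v$ may have poles, that is, it is locally the sum of a smooth and a meromorphic vector field.

\begin{lem}\label{lem:first}
Under the same assumptions, there are a nonempty open set $M_0\subset M$ and a vector field $v$, possibly with poles, such that $\db v=\mu$ off the poles and $u_{\alpha_\xi}-v\alpha_\xi$ is constant on $X$ for each $\xi\in M_0$. Moreover, $v\alpha_0\in\cD_0$ for some $0\ne\alpha_0\in\Omega$.
\end{lem}

\subsection{The theta divisor}\label{ss:theta}
If $\Theta(\xi)=0$, then $S_\xi(z,z)=\alpha_\xi(z)$, and \eqref{eq:prod} becomes
\[
S_\xi(a,z)S_\xi(z,b)=S_\xi(a,b)\alpha_\xi(z).
\]
So $\xi\in M$ if and only if $S_\xi\not\equiv0$, and in that case
\[
S_\xi(a,b)=s_\xi(a)\,t_\xi(b),\qquad \alpha_\xi=s_\xi t_\xi.
\]
The factors are holomorphic on $\D$, because $S_\xi$ has no polar component of the form $a=\text{const}$ or $b=\text{const}$. Locally, they can be chosen to depend holomorphically on $\xi$.

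Let $s_\xi(x)=0$. Then $\Theta$ vanishes at $\xi_b:=\xi+[x]-[b]$ for all $b$. Computing $S_{\xi_b}(\cdot,x)$, we see that if $t_\xi(b)\neq0$, then
\begin{equation}\label{eq:slide}
\xi_b\in M\quad\text{and}\quad s_{\xi_b}=\text{const}\cdot s_\xi\,\frac{E(\cdot,b)}{E(\cdot,x)}.
\end{equation}
Thus the zero $x$ slides to $b$, while the zeros of $s_\xi$ over other points of $X$ stay fixed. In the same way, a zero $y$ of $t_\xi$ slides to $a$ when $\xi$ is replaced by $\xi+[a]-[y]$. The two situations are interchanged on replacing $\Theta(\xi)$ by $\Theta(-\xi)$, which preserves \eqref{eq:prod}.

A function of valence at least $k$ has at least $k$ simple preimages over uncountably many values. So in choosing such preimages we can avoid any given countable set.

\begin{lem}\label{lem:nonempty}
$M\ne\emptyset$. In case {\rm(a)}, there is $\xi\in M$ such that $s_\xi$ has a simple zero.
\end{lem}

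\begin{proof}
Let $\pi(b_1)\ne\pi(b_2)$. The function $F=S_0(\cdot,b_2)/S_0(\cdot,b_1)$ equals $\omega^0_{a,b_2}/\omega^0_{a,b_1}$, so it is defined on $X$. It has a zero at $b_1$ and a pole at $b_2$. Choose simple preimages $a_1,a_2$ of one value, and in case (a) a third one $a_3$. We take them over distinct points of $X$, away from the zeros and poles of $S_0(\cdot,b_1)$ and $S_0(\cdot,b_2)$.

By \eqref{eq:fay} with $\xi=0$, the function $z\mapsto\Theta([a_1]+[z]-[b_1]-[b_2])$ has a simple zero at $a_2$, and in case (a) also at $a_3$. Take $\xi=[a_1]+[a_2]-[b_1]-[b_2]$. Then this function is $E(z,a_2)S_\xi(z,a_2)$, and both assertions follow.
\end{proof}

\subsection{Proof of Lemma \ref{lem:first} in case (a)}\quad\par

\textbf{Step 1: three moving zeros.} Let $x$ be a simple zero of $s_\xi$. It extends to a holomorphic function $x(\xi')$ for $\xi'\in M$ near $\xi$. Differentiating $\Theta(\xi'+[x(\xi')]-[b])=0$, we find that every $\alpha_{\xi_b}$ annihilates $T_\xi M\cap\ker dx$, which has codimension at most $2$ in $H$. Since $\alpha_{\xi_b}$ is nonzero and vanishes at $b$ for generic $b$, these forms span a space of dimension exactly $2$. Let $\gamma_1,\gamma_2$ be a basis.

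By (a), $\gamma_1/\gamma_2$ has three simple preimages $z_0,z_1,z_2$ of one value, over distinct points of $X$ and away from the zeros of $\gamma_2\alpha_\xi$. Put $\xi^0=\xi_{z_0}$. Then $\alpha_{\xi^0}$ has simple zeros at $z_0,z_1,z_2$. By \eqref{eq:slide}, $z_0$ is a zero of $s_{\xi^0}$, while $z_1$ and $z_2$ are zeros of $t_{\xi^0}$.

These zeros extend to holomorphic functions $z_j$ on a connected neighbourhood $M_0$ of $\xi^0$ in $M$. The vector fields $V_j=\kappa(z_j)$ are tangent to $M_0$, and the integral curves of $V_j$ are the curves along which $z_j$ slides. Hence $V_1z_2=V_2z_1=0$.

When $z_0$ slides from $\xi^0$, the three zeros stay in a common fibre of $\gamma_1/\gamma_2$. So $V_0z_j\neq0$ at $\xi^0$ for $j=1,2$. Differentiating $\alpha_\xi(z_j(\xi))=0$ gives
\[
\alpha_\xi'(z_j)\,V_iz_j=-\Theta''(\xi)\bigl(\kappa(z_i),\kappa(z_j)\bigr),
\]
and the right-hand side is symmetric in $i,j$. After shrinking $M_0$, we therefore have
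\begin{equation}\label{eq:move}
V_0z_j\ne0\quad\text{and}\quad V_jz_0\ne0\quad\text{on }M_0\qquad(j=1,2).
\end{equation}

\textbf{Step 2: a holomorphic function $F$ on $M_0$ with $V_0F=V_1F=V_2F=0$ is constant.} Let $\mathcal N$ be the set of holomorphic vector fields on $M_0$ that annihilate $F$. It is closed under Lie brackets and under multiplication by functions. It contains
\[
[V_j,V_0]=(V_jz_0)\kappa'(z_0)-(V_0z_j)\kappa'(z_j)\qquad(j=1,2).
\]
By \eqref{eq:move}, it contains fields of the form $\kappa'(z_2)-c\,\kappa'(z_1)$ and $\kappa'(z_0)-c_1\kappa'(z_1)$. If it contains $Y_k=\kappa^{(k)}(z_0)-c_k\kappa'(z_1)$, then it also contains
\[
[V_2,Y_k]=(V_2z_0)\kappa^{(k+1)}(z_0)-(V_2c_k)\kappa'(z_1)-(Y_kz_2)\kappa'(z_2).
\]
By induction, $\mathcal N$ contains a field of the form $Y_k$ for every $k\ge1$.

At a point $\xi\in M_0$, extend $dF$ to an element $\varphi\in H^*=\Omega$. Adding a multiple of $\alpha_\xi$, we can make $\varphi'(z_1)=0$. Then $\varphi$ vanishes to infinite order at $z_0$, so $\varphi=0$.

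\textbf{Step 3: the vector field.} For $\xi\in M_0$ and $j=0,1,2$, put
\[
v_{\xi,j}=\frac{u_{\alpha_\xi}-u_{\alpha_\xi}(z_j(\xi))}{\alpha_\xi}.
\]
Locally $u_\alpha=v_0\alpha+h_\alpha$, where $\db v_0=\mu$ and $h_\alpha$ is holomorphic. So $v_{\xi,j}$ is a vector field with poles, it satisfies $\db v_{\xi,j}=\mu$, and it depends holomorphically on $\xi$.

We claim that $v_{\xi,j}$ does not change when $z_j$ slides. By symmetry we may take $j=0$. Let $x=z_0(\xi)$, and let $b\ne x$ be close to $x$. For generic $c$, the point $\zeta=\xi+[c]-[b]$ satisfies
\[
\Theta(\zeta)=s_\xi(c)t_\xi(b)E(c,b)\ne0.
\]
By \eqref{eq:prod}, $\alpha=\omega^\zeta_{b,c}$ and $\beta=\omega^\zeta_{x,c}$ are nonzero multiples of $\alpha_\xi$ and $\alpha_{\xi_b}$, respectively. By \eqref{eq:swap}, $\alpha\,\omega^\zeta_{x,p}=\beta\,\omega^\zeta_{b,p}$. We pair this identity with $\mu$ and apply \eqref{eq:res}, which gives
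\[
S_\zeta(x,p)\bigl(u_\alpha(p)-u_\alpha(x)\bigr)=S_\zeta(b,p)\bigl(u_\beta(p)-u_\beta(b)\bigr).
\]
Multiplying by $S_\zeta(p,c)$, we get $(u_\alpha-u_\alpha(x))\beta=(u_\beta-u_\beta(b))\alpha$. This proves the claim.

Along an integral curve of $V_0$, the poles of $v_{\xi,0}$ are thus fixed, whereas $z_1$ and $z_2$ move by \eqref{eq:move}. So for a dense set of $\xi$, the field $v_{\xi,0}$ is regular at $z_1$ and $z_2$, and $u_{\alpha_\xi}$ takes the same value at $z_0,z_1,z_2$. By continuity, $v_{\xi,0}=v_{\xi,1}=v_{\xi,2}=:v_\xi$ on all of $M_0$.

Shrink $M_0$ so that no $\alpha_\xi$ vanishes on some fixed disc. For $p$ in that disc, Step 2 applies to $F(\xi)=v_\xi(p)$. Since $v_\xi-v_{\xi'}$ is meromorphic, $v=v_\xi$ is independent of $\xi$.

Finally, the forms $\alpha_\xi$ span a space of dimension at least $2$, because their zeros move. So $u_{\alpha_0}-v\alpha_0=0$ for some $\alpha_0\ne0$ in that space. \qed

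\subsection{Proof of Lemma \ref{lem:first} in cases (b) and (c)}
By Lemma \ref{lem:nonempty}, $M\ne\emptyset$, and in particular $\Omega\ne0$. It is enough to show that the holomorphic forms
\[
W(\alpha,\beta)=u_\alpha\beta-u_\beta\alpha\qquad(\alpha,\beta\in\Omega)
\]
vanish on some open set, for a suitable normalization of the $u_\alpha$. Indeed, we can then take $v=u_{\alpha_0}/\alpha_0$ for any $\alpha_0\ne0$, and $M_0=M$.

Call a value of $f$ \emph{full} if it has two simple preimages. The full values form a nonempty open set, and $1/(f-c)$ is bounded outside a compact set when $c$ is full. We may assume that $\infty$ is full. Let $X_2$ be the preimage of the set of finite full values.

\subsubsection{Case (c)}
The function $u_\alpha+u_\alpha\circ\iota$ is holomorphic and lies in $\cD_0$, so it is constant. We normalize $u_\alpha$ to be odd.

Let $x\in X_2$ and $\alpha(x)=0$. Let $\omega$ be the odd part of $\eta_{a,b}$, where $\pi(a)=x$ and $\pi(b)=\iota x$. Adding an element of $\Omega$, we can make $\omega$ vanish on the fibre over another finite full value $c$. With $F=(f-c)/(f-f(x))$, both $F\alpha$ and $\omega/F$ belong to $\Omega$. By \eqref{eq:res},
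\[
0=\Lambda_\mu(F\alpha,\omega/F)=\langle\mu,\alpha\omega\rangle=-4\pi i\,u_\alpha(x).
\]
Applying this to $\beta(x)\alpha-\alpha(x)\beta$, for arbitrary $\alpha,\beta\in\Omega$, we get $W(\alpha,\beta)(x)=0$.

\subsubsection{Case (b)}
Let $x\in X_2$ and $c=f(x)$, and let $y=\iota x$ be the other preimage of $c$. We use $f$ as a coordinate at $x$ and at $y$. If $\alpha(x)=\alpha(y)=0$, then $u_{\alpha/(f-c)}-u_\alpha/(f-c)$ is meromorphic and tends to $0$ along $Z$. It vanishes by Lemma \ref{lem:priv}, so $u_\alpha(x)=0$. By Lemma \ref{lem:indep}, there are unique numbers $n(x),m(x)$ such that
\[
u_\alpha(x)=n(x)\alpha(x)+m(x)\alpha(y)\qquad(\alpha\in\Omega).
\]
Then $W(\alpha,\beta)(x)=m(x)\bigl(\alpha(y)\beta(x)-\beta(y)\alpha(x)\bigr)$. So $m$ is holomorphic on $X_2$, and it suffices to prove that it vanishes on one component.

For large $r$, the set $K=\{|f|\ge r\}$ consists of two closed discs about the poles $p_1,p_2$ of $f$. Modifications do not change $W$, so we may assume that $\mu=0$ on $K$. For $x\notin K$ and $c=f(x)$, put
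\[
\psi=\min(|f-c|,2r),\qquad I(x)=\int_X\psi\,|dG_x|^2<\infty.
\]
We claim that $I$ is bounded and that $I(Z)\to0$ almost surely.

By the symmetry of the Green function and the maximum principle, $G_x\lesssim1$ on $\{|f|\ge4r\}$. Hence, by the maximum principle again, $G_x\le\log(C/|f-c|)$ on $\{|f|\le4r\}$. The function $\psi G_x$ belongs to $\cD_0$ and vanishes at $x$, so $\int d(\psi G_x)\wedge*dG_x=0$. The inequalities of Schwarz and H\"older now give
\[
I(x)\le\int G_x^2\,\frac{|d\psi|^2}{\psi}\lesssim\Bigl(\int_{|f|<3r}G_x^8\,|df|^2\Bigr)^{1/4}.
\]
Here we used that $f$ has valence $2$, so that $\int_{|f|<3r}|f-c|^{-4/3}|df|^2\lesssim1$. For the same reason, the functions $G_x$ are bounded in $L^9$ of the finite measure $|df|^2$ on $\{|f|<3r\}$. Almost surely they tend to $0$ pointwise when $x$ follows $Z$. The claim follows.

Let $\omega_x=-2\partial G_x$, an admissible form whose only pole is at $x$, with residue $1$. By Lemma \ref{lem:indep}, there are $\gamma_1,\gamma_2\in\Omega$ with $\gamma_j(p_k)=\delta_{jk}$ in fixed coordinates. For $x\in X_2\setminus K$, the form
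\[
\beta=(f-c)\Bigl(\omega_y-\sum_j\omega_y(p_j)\gamma_j\Bigr)
\]
belongs to $\Omega$ and satisfies $\beta(x)=0$ and $\beta(y)=1$. Also $|\omega_y(p_j)|\lesssim1$, because $G_y\lesssim1$ near $p_j$. By \eqref{eq:res} and Schwarz's inequality,
\begin{equation}\label{eq:m}
|m(x)|=|u_\beta(x)|\lesssim\int_{X\setminus K}|\beta||\omega_x|\lesssim I(x)^{1/2}\bigl(I(y)^{1/2}+1\bigr)\lesssim I(x)^{1/2}.
\end{equation}

Let $X_2'$ be the open set of points whose value under $f$ is taken twice, counting multiplicity. The involution $\iota$ extends to $X_2'$, and $X_2'\setminus X_2$ is countable. Start $Z$ at $x\in X_2$. Until $Z$ leaves $X_2'$, the process $\iota Z$ is a time change of Brownian motion started at $\iota x$. The two paths cannot both end at points of $X\setminus X_2'$, since the common value of $f$ at those points would be taken twice.

So, after replacing $x$ by $\iota x$ if necessary, with positive probability $Z$ stays in $X_2'$, and hence in $X_2$, for its whole life. On this event $m(Z)\to0$, by \eqref{eq:m}. By Lemma \ref{lem:priv}, $m$ vanishes on a component of $X_2$. \qed

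\subsection{Proof of Proposition \ref{prop:field}}
Let $v$ and $M_0$ be given by Lemma \ref{lem:first}, and fix $\xi^0\in M_0$. Let $\Omega_1$ be the closed span of the forms $\alpha_\xi$, $\xi\in M_0$, and let $P$ be the orthogonal projection of $\Omega$ onto $\Omega_1^\perp$. Since $P\Theta'$ vanishes on $M_0$, the map
\[
\Phi=P\Theta'/\Theta
\]
is holomorphic on a neighbourhood of $\xi^0$ in $H$. Put $R=\Phi'(\xi^0)$, a bounded operator from $H$ to $\Omega$.

Choose a small disc $\Delta\subset\D$, embedded in $X$, whose closure contains no pole of $v$ and no zero of $\alpha_{\xi^0}$. We take it so small that $\xi^0+[a]-[b]$ lies in the above neighbourhood for all $a,b\in\Delta$. After a modification, $v=0$ and $\mu=0$ on $\Delta$. For $\alpha\in\Omega_1$, the function $u_\alpha$ is then constant on $\Delta$. So \eqref{eq:res} gives
\begin{equation}\label{eq:ann}
\langle\mu,\alpha\omega\rangle=0
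\end{equation}
for $\alpha\in\Omega_1$ and every admissible $\omega$ whose poles lie in $\Delta$ and whose residues have sum zero.

\textbf{Step 1: for $a,b\in\Delta$,}
\begin{equation}\label{eq:lin}
\Phi(\xi^0+[a]-[b])=\Phi(\xi^0)+R([a]-[b]).
\end{equation}
Let $\lambda\in H$ annihilate $\Omega_1$. Then $\lambda$ is tangent to $M$ at $\xi^0$, and $\lambda(\Phi)=\partial_\lambda\Theta/\Theta$. For $\xi\in M$ near $\xi^0$ and $a\ne b$, the factorization of $S_\xi$ shows that
\[
\partial_a\partial_b\log\Theta(\xi+[a]-[b])=\partial_a\partial_b\log E(a,b),
\]
which is independent of $\xi$. Differentiate in the direction $\lambda$. As these $\lambda$ separate the points of $\Omega_1^\perp$, we get $\partial_a\partial_b\Phi(\xi^0+[a]-[b])=0$. Thus $\partial_a\Phi(\xi^0+[a]-[b])$ does not depend on $b$, and for $b=a$ it equals $R\kappa(a)$. This proves \eqref{eq:lin}.

\textbf{Step 2: the forms $\sigma_a=B_a+R\kappa(a)$ satisfy}
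\begin{equation}\label{eq:sigma}
\langle\mu,\sigma_a\sigma_d\rangle=0\qquad(a,d\in\Delta).
\end{equation}
Let $a,b,c,d\in\Delta$ be distinct, and put $\zeta=\xi^0+[c]-[d]$. By \eqref{eq:prod}, $\omega^\zeta_{d,c}$ is a multiple of $\alpha_{\xi^0}$. So \eqref{eq:swap} and \eqref{eq:ann} give $\langle\mu,\omega^\zeta_{a,c}\,\omega^\zeta_{d,b}\rangle=0$.

The function $\Theta$ does not vanish at $\zeta$, nor at $\xi^0+[a]-[d]$ and $\xi^0+[c]-[b]$. By \eqref{eq:prod} and \eqref{eq:lin}, the forms $\omega^\zeta_{a,c}$ and $\omega^\zeta_{d,b}$ are therefore, modulo $\Omega_1$, nonzero multiples of
\[
\eta_{a,c}+R([a]-[c])\quad\text{and}\quad\eta_{d,b}+R([d]-[b]).
\]
By \eqref{eq:ann}, $\mu$ annihilates the product of these two forms. Differentiating in $a$ and $d$, we get \eqref{eq:sigma}.

\textbf{Step 3: $v$ is smooth, and $v\omega\in\cD_0$ whenever $\omega\in\Omega$ or $\omega=B_d$ with $d\in\Delta$.} Put $g=\mu\sigma_d\in L^2$. Let $\gamma\in\Omega=H^*$ be the functional $\lambda\mapsto-\frac1{2\pi i}\int g\wedge R\lambda$. The form $\varrho=g+\mathcal Bg+\gamma$ is closed and lies in $L^2$. It is smooth because $g$ is. By \eqref{eq:sigma},
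\[
\varrho(a)=-\frac1{2\pi i}\int g\wedge\sigma_a=0\qquad(a\in\Delta).
\]
Off the poles of $v$, the form $\varrho-d(v\sigma_d)$ is closed and of type $(1,0)$, hence holomorphic. It vanishes on $\Delta$, so it vanishes identically. Thus $v\sigma_d$ extends to a smooth function in $\cD$. By Lemma \ref{lem:ratio}, with $f_1=v\alpha_0$, it belongs to $\cD_0$.

For any $\beta\in\Omega$, \eqref{eq:res} now gives
\[
0=\int\db(v\sigma_d)\wedge\beta=\int\db u_\beta\wedge\sigma_d=-2\pi i\,u_\beta'(d).
\]
So the meromorphic function $u_\beta-v\beta$ is constant on $\Delta$, and hence on $X$. Therefore $v\beta$ is smooth and, by Lemma \ref{lem:ratio}, it lies in $\cD_0$. The same is then true of $vB_d=v\sigma_d-vR\kappa(d)$. For every $p$ there is $d\in\Delta$ with $B_d(p)\ne0$, because $d\mapsto B_d(p)$ is meromorphic and has a pole. So $v$ has no poles.

\textbf{Step 4: proof of \eqref{eq:goal}.} Let $\eta$ be as in \eqref{eq:goal}, and put $g=\db(v\eta)\in L^2$. For $\omega$ as in Step 3 we have
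\[
\int g\wedge\omega=\int d\bigl((v\omega)\eta\bigr)=0,
\]
because $v\omega\in\cD_0$ and $d\eta$ has compact support. Taking $\omega\in\Omega$, we get $g=\db u$ with $u\in\cD_0$. Taking $\omega=B_d$, we get $u'=0$ on $\Delta$. So the holomorphic function $u-v\eta$ is constant. Hence $v\eta\in\cD$, and Lemma \ref{lem:ratio} shows that $v\eta\in\cD_0$. \qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:torelli}}\label{sec:main}

The theorem will follow from Proposition \ref{prop:field} and the next result.

\begin{prop}\label{prop:flow}
Let $X$ be saturated and covered by $\D$. Let $v$ be a smooth vector field that vanishes on a disc $\Delta$ and satisfies \eqref{eq:goal}. If $\mu=\db v$ is bounded, then $\mu$ annihilates $Q(X)$.
\end{prop}

Saturation enters through an extension lemma, which we prove first.

\begin{lem}\label{lem:glue}
Let $X$ and $X'$ be covered by $\D$, with $X$ saturated. Let $\phi:U'\to U$ be a biholomorphism between open sets of full measure in $X'$ and $X$. If $\phi^*\cE(X)=\cE(X')$, then $\phi$ extends to a holomorphic embedding $X'\to X$.
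\end{lem}

\begin{proof}
The map $\phi^*$ is unitary on $L^2$ and commutes with $*$. So it maps closed $L^2$ forms to closed $L^2$ forms. If $\pi(b)\in U$, then $B_b$ agrees with a closed $L^2$ form outside an arbitrarily small disc about $\pi(b)$. Hence $\phi^*B_b$ extends holomorphically across $X'\setminus U'$.

Let $\mathcal F$ be the field of meromorphic functions $F$ on $X$ such that $F\circ\phi$ extends to a meromorphic function $F'$ on $X'$. It contains the quotients of linear combinations of these forms $B_b$. Such combinations have arbitrary jets at finitely many given points. Indeed, a linear relation between the jets would be a relation between functions of $b$ with different poles. So $\mathcal F$ separates points and provides local coordinates on $X$. By symmetry, the functions $F'$ do the same on $X'$.

Let $\mathcal G\subset X'\times X$ be the closure of the graph of $\phi$. We have $F'(p')=F(p)$ for $(p',p)\in\mathcal G$, so both projections are injective on $\mathcal G$. Given $(p',p)\in\mathcal G$, a generic linear combination provides $F\in\mathcal F$ such that $F$ and $F'$ are local coordinates at $p$ and $p'$. The map $\psi=F^{-1}\circ F'$, defined on a disc about $p'$, agrees with $\phi$ on a nonempty open set. So $G\circ\psi=G'$ for all $G\in\mathcal F$, and $\psi=\phi$ wherever both are defined. It follows that $\mathcal G$ is the graph of a biholomorphism between open sets. Since $\mathcal G$ is closed, gluing $X$ and $X'$ along it gives a Hausdorff Riemann surface $Y$.

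The set $Y\setminus X\subset X'$ is closed and has measure zero. If $f\in C_c^\infty(X')$, then $df$ is a limit in $L^2(Y)$ of forms $df_n$ with $f_n\in C_c^\infty(X)$. For suitable constants $c_n$, a subsequence of $f_n-c_n$ converges to $f$ outside a polar set. So every such $f$ is constant on $Y\setminus X$, apart from a polar set. This forces $Y\setminus X$ to be polar: otherwise two disjoint closed discs in $X'$ would both meet it in non-polar sets. As $X$ is saturated, $Y=X$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:flow}}
Let $k>\|\mu\|_\infty$. Let $\mathbf v=v+\bar v$ be the real vector field associated with $v$, and let $\cL$ be its Lie derivative. Let $\phi_t:U_t\to U_{-t}$ be its flow, defined on its maximal open domain.

The commutator $A=\cL*-*\cL$ acts pointwise on $1$-forms, with norm $2|\mu|$. Hence $\phi_t$ is $e^{2k|t|}$-quasiconformal, and $\|\phi_t^*\omega\|\le e^{k|t|}\|\omega\|$. If $\sigma\in L^2$ is smooth, closed, and harmonic off a compact set, then \eqref{eq:goal} gives
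\begin{equation}\label{eq:lie}
\sigma(\mathbf v)\in\cD_0,\qquad \cL\sigma=d(\sigma(\mathbf v))\in\cE.
\end{equation}

\textbf{Step 1: $U_t$ has full measure.} By symmetry we may fix $t>0$. For a locally Lipschitz $f\in\cD$, let $\operatorname{Var}f(x)$ be the variation of $s\mapsto f(\phi_sx)$ on the part of $[0,t]$ where the trajectory exists. The derivative of this function is $(\phi_s^*df)(\mathbf v)$ at $x$. So for every compact set $K$,
\[
\int_K\operatorname{Var}f\lesssim\|df\|.
\]
Thus $f$ is bounded along almost every trajectory up to time $t$. If $x\notin U_t$, the trajectory leaves every compact set by time $t$. Applying the estimate to $f-f_n$, with $f_n\in C_c^\infty$, we see that each such $f\in\cD_0$ tends to $0$ along the trajectory of almost every $x\notin U_t$. If $X$ is parabolic, it suffices to take $f=1$.

Let $X$ be non-parabolic. Let $h\in\cD_0$ be the Green potential of a smooth $2$-form $\nu\ge0$, not identically zero, with compact support in $\Delta$. Then $h>0$. Put $u=\mathbf vh$, which lies in $\cD_0$ by \eqref{eq:lie}. Since $\cL\nu=0$, the $L^2$ form $*du+A\,dh=\cL*dh$ is closed.

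We now use Stampacchia's truncation method. For $j\ge0$, let
\[
f_j=(-u-8kjh)_+\in\cD_0,\qquad N_j=\|dh\|_{L^2(\{f_j>0\})}.
\]
As $f_j=0$ on $\Delta$, we have $\int df_j\wedge*dh=0$. Hence $\|df_j\|^2=\int df_j\wedge A\,dh$, and so $\|df_j\|\le2kN_j$. On the set $\{f_{j+1}>0\}$ we have $d(f_j-f_{j+1})=8k\,dh$. Therefore $8kN_{j+1}\le4kN_j$, and $\|df_j\|\lesssim2^{-j}$.

It follows that the locally finite sum $\sum_j(3/2)^jf_j$ belongs to $\cD$. It is thus bounded along almost every trajectory, and there
\[
-u\le8kjh+C_x(2/3)^j\qquad(j\ge0).
\]
Choosing $j$ of the order of $\log(1/h)$ when $h$ is small, we get
\[
\frac d{ds}h(\phi_sx)=u\ge-C_x'\,h\,(1+|\log h|).
\]
So $h$ cannot tend to $0$ in finite time along such a trajectory. Since $h\in\cD_0$, the complement of $U_t$ has measure zero.

\textbf{Step 2: $\phi_t^*\cE=\cE$.} By Step 1, the operators $T_t=\phi_t^*$ form a strongly continuous group on $L^2$ that preserves $\int\omega\wedge\omega'$. Let $\Pi$ be the orthogonal projection onto $\cE$.

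If $\omega$ is smooth with compact support, then \eqref{eq:lie} applies to $\Pi\omega$ and to $\sigma=*^{-1}(1-\Pi)\omega$. Hence
\[
\Pi\cL\omega-\cL\Pi\omega=\Pi\cL*\sigma=\Pi A\sigma=N\omega,\qquad N:=\Pi A*^{-1}(1-\Pi).
\]
The operator $N$ is bounded and $N\Pi=0$.

Let $\omega,\omega'$ be smooth with compact support in $U_{-t}$. For $s$ between $0$ and $t$, the forms $T_s\omega$ and $T_s\omega'$ are smooth with compact support, and
\[
\frac d{ds}\int\Pi T_s\omega\wedge T_s\omega'=\int NT_s\omega\wedge T_s\omega'.
\]
Such forms are dense in $L^2$, so $T_{-t}\Pi T_t=\Pi+\int_0^tT_{-s}NT_s\,ds$. For $\omega\in\cE$, the function $y(t)=(1-\Pi)T_t\omega$ therefore satisfies
\[
y(t)=-\int_0^tT_{t-s}Ny(s)\,ds.
\]
By Gronwall's lemma, $y=0$. Since this holds for $t$ of either sign, $T_t\cE=\cE$.

\textbf{Step 3: conclusion.} Let $X'$ be $X$ with the complex structure defined by the Beltrami coefficient of $\phi_t$. Null sets and the space $\cE$ are quasiconformal invariants, so Lemma \ref{lem:glue} applies. It shows that $\phi_t$ extends to a quasiconformal embedding of $X$ into itself. This is a homeomorphism, with inverse the extension of $\phi_{-t}$.

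We may assume that $0\in\Delta$. Let $\Phi_t$ be the lift of $\phi_t$ to $\D$ that fixes $\Delta$ pointwise. On each compact subset of $\D$, it coincides for small $t$ with the flow of the lift of $v$. So its Beltrami coefficient $\mu_t$ satisfies $|\mu_t|\le k|t|$, and $\mu_t/t\to\mu$ pointwise. Extend $\Phi_t$ to the sphere by reflection. It fixes $0$, $\infty$ and a third point independent of $t$.

By the Ahlfors--Bers theorem on differentiable dependence on parameters \cite{AB}, the quotients $(\Phi_t-\mathrm{id})/t$ converge uniformly on $\overline\D$ as $t\to0$. Thus the lift of $v$ extends continuously to $\overline\D$. It is tangent to the unit circle, because $\Phi_t$ preserves the circle. The hypotheses also hold for $iv$, so $iv$ is tangent too. Hence $v=0$ on the circle.

By Stokes' theorem, $\int_\D\mu p\,d\bar z\wedge dz=0$ for every polynomial $p$. Polynomials are dense in $Q(\D)$, and the Poincar\'e series maps $Q(\D)$ onto $Q(X)$ (see \cite{GL}). So $\mu$ annihilates $Q(X)$. \qed

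\subsection{Proof of Theorem \ref{thm:main}}
Since $\cP(X)=\cP(\widehat X)$, we may assume that $X$ is saturated. The sphere and the tori are trivial cases, so we may also assume that $X$ is covered by $\D$.

Suppose first that $X$ is planar, say $\infty\in X\subset\widehat\C$. By saturation, every neighbourhood of a point of $F=\widehat\C\setminus X$ meets $F$ in a non-polar set. In particular, $X$ is non-parabolic. By Bers' theorem \cite{Be}, the integrable rational quadratic differentials with poles in $F$ are dense in $Q(X)$. They are spanned by the products
\[
\Bigl(\frac{dz}{z-e_1}-\frac{dz}{z-e_2}\Bigr)\Bigl(\frac{dz}{z-e_3}-\frac{dz}{z-e_4}\Bigr),
\]
with distinct $e_j\in F$, and these depend continuously on the $e_j$ in the $L^1$ norm. Average each $e_j$ with respect to a probability measure of finite logarithmic energy, supported in $F$ close to $e_j$. Both factors then become elements of $\Omega$. Hence $\cP(X)=Q(X)$.

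Now let $X$ be non-planar. Every bounded functional on $Q(X)$ is represented by a unique bounded harmonic Beltrami differential, that is, one of the form $\mu=(1-|z|^2)^2\bar\varphi$ with $\varphi$ holomorphic (see \cite{GL}). In particular, $\mu$ is smooth. Suppose that it annihilates $\cP(X)$. If $X$ is not hyperelliptic, we are in case (a) or (b) of Proposition \ref{prop:field}. By Proposition \ref{prop:flow}, $\mu$ annihilates $Q(X)$. The Hahn--Banach theorem gives (1).

Let $X$ be hyperelliptic, with $f$ of valence $2$. On a parabolic surface, the values taken fewer times than the valence form a polar set (Heins \cite{He}). So the sheet interchange is defined off a closed polar set. Removing such a set does not change $\cE$, so by Lemma \ref{lem:glue} the sheet interchange extends to an involution $\iota$ of $X$.

An even element of $\Omega$ descends to a square integrable holomorphic form on the sphere minus a polar set, so it vanishes. Thus $\iota^*=-1$ on $\Omega$, and all products are even. If $\mu$ annihilates $\cP(X)$, then so does $\mu+\iota^*\mu$. By case (c) of Proposition \ref{prop:field} and Proposition \ref{prop:flow}, $\mu+\iota^*\mu$ annihilates $Q(X)$. So $\mu$ annihilates all even elements of $Q(X)$, which proves the equality in (2).

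Finally, if the genus is at least $3$, then $\dim\Omega\ge3$. So some $\alpha\ne0$ in $\Omega$ vanishes on the fibres over two finite full values $c_1,c_2$. Then
\[
\frac{\alpha\,df}{(f-c_1)(f-c_2)}
\]
is a nonzero odd element of $Q(X)$. \qed

\subsection{Proof of Corollary \ref{cor:torelli}}
We have $\Lambda_\mu=0$ if and only if $\mu$ annihilates $\cP(X)$, and $\cP(X)=Q(X)$ by Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:weak}}\label{sec:weak}

The inequality $\|\Lambda_\mu\|\le\|\mu\|_T$ follows from Schwarz's inequality. The map $\mu\mapsto\Lambda_\mu$ is the adjoint of the multiplication map from the projective tensor product $\Omega\widehat\otimes\Omega$ to $Q(X)$. By the open mapping theorem, it is therefore enough to prove that
\[
\|\mu\|_\infty\le C\|\Lambda_\mu\|
\]
for harmonic Beltrami differentials $\mu$.

We first note that a surface whose injectivity radius is bounded below is saturated. Indeed, a nonempty compact polar set is never uniformly perfect \cite{Po}. So a hyperbolic surface that is not saturated contains essential annuli of arbitrarily large modulus.

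\subsection{Proof of case (2)}
If the estimate fails, there are harmonic $\mu_n$ and points $p_n$ such that
\begin{equation}\label{eq:contra}
\|\mu_n\|_\infty=1,\qquad|\mu_n(p_n)|\ge\tfrac12,\qquad\|\Lambda_{\mu_n}\|\to0.
\end{equation}
Using the covering group, we may assume that the $p_n$ stay in a compact set. A subsequence of $\mu_n$ then converges locally uniformly to a harmonic $\mu\ne0$. By dominated convergence, $\Lambda_\mu=0$. This contradicts Corollary \ref{cor:torelli}.

\subsection{Proof of case (1)}
If the assertion fails for some $r$ and $\lambda$, then \eqref{eq:contra} holds on a sequence of surfaces $X_n$ that satisfy the two lower bounds and whose areas are infinite or tend to infinity.

Along a subsequence, $(X_n,p_n)$ converges geometrically to an open pointed hyperbolic surface $(X,p)$ with injectivity radius at least $r$. That is, larger and larger compact parts of $X$ embed in $X_n$ by maps whose lifts converge smoothly to the identity of $\D$. We may also assume that $\mu_n$ converges locally uniformly to a harmonic $\mu\ne0$ on $X$.

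Transplanting test functions to $X_n$, we see that the bottom of the spectrum of $X$ is at least $\lambda$. For compact $X_n$, the contribution of the mean value disappears in the limit because the area tends to infinity. So $X$ is non-parabolic and saturated. By Corollary \ref{cor:torelli}, it only remains to show that $\Lambda_\mu=0$.

Let $\alpha,\beta\in\Omega(X)$ be unit vectors and let $0<\varepsilon<1$. Since $X$ is complete, there is $\chi\in C_c^\infty(X)$ with $0\le\chi\le1$, $|d\chi|\le\varepsilon$ and $\|(1-\chi)\alpha\|+\|(1-\chi)\beta\|\le\varepsilon$. Let $\alpha_n$ and $\beta_n$ be the $(1,0)$-parts of the transplants of $\chi\alpha$ and $\chi\beta$ to $X_n$. For large $n$, the hyperbolic $L^2$ norms of $d\alpha_n$ and $d\beta_n$ are at most $2\varepsilon$.

Write $\alpha_n=\widetilde\alpha_n+\partial f_n$, with $\widetilde\alpha_n\in\Omega(X_n)$ and $f_n\in\cD_0(X_n)$. If $X_n$ is compact, we take $f_n$ with mean zero. Integration by parts and the spectral gap give
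\[
\|\partial f_n\|^2=\Bigl|\int\bar f_n\,d\alpha_n\Bigr|\le2\varepsilon\|f_n\|_{L^2}\le2\varepsilon\sqrt{2/\lambda}\,\|\partial f_n\|.
\]
Thus $\|\alpha_n-\widetilde\alpha_n\|\lesssim\varepsilon$, and likewise for $\beta_n$. Consequently,
\[
|\langle\mu,\chi^2\alpha\beta\rangle|=\lim_n|\langle\mu_n,\alpha_n\beta_n\rangle|\lesssim\varepsilon+\limsup_n|\Lambda_{\mu_n}(\widetilde\alpha_n,\widetilde\beta_n)|=\varepsilon.
\]
Letting $\varepsilon\to0$, we get $\Lambda_\mu(\alpha,\beta)=0$. This contradiction completes the proof. \qed

\begin{thebibliography}{ACGH}
\bibitem[Ac]{Ac} R. D. M. Accola, \emph{Some classical theorems on open Riemann surfaces}, Bull. Amer. Math. Soc. 73 (1967), 13--26.
\bibitem[AB]{AB} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960), 385--404.
\bibitem[AS]{AS} L. Ahlfors and L. Sario, \emph{Riemann Surfaces}, Princeton University Press, 1960.
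\bibitem[An]{An} A. Andreotti, \emph{On a theorem of Torelli}, Amer. J. Math. 80 (1958), 801--828.
\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of Algebraic Curves I}, Springer, 1985.
\bibitem[Be]{Be} L. Bers, \emph{An approximation theorem}, J. Analyse Math. 14 (1965), 1--4.
\bibitem[CR]{CR} R. Coifman and R. Rochberg, \emph{Representation theorems for holomorphic and harmonic functions in $L^p$}, Ast\'erisque 77 (1980), 11--66.
\bibitem[Do]{Do} J. L. Doob, \emph{Boundary properties of functions with finite Dirichlet integrals}, Ann. Inst. Fourier 12 (1962), 573--621.
\bibitem[Fa]{Fa} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984), 387--424.
\bibitem[Fay]{Fay} J. Fay, \emph{Theta Functions on Riemann Surfaces}, Lecture Notes in Math. 352, Springer, 1973.
\bibitem[FKT]{FKT} J. Feldman, H. Kn\"orrer and E. Trubowitz, \emph{Riemann Surfaces of Infinite Genus}, CRM Monograph Series 20, Amer. Math. Soc., 2003.
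\bibitem[GL]{GL} F. Gardiner and N. Lakic, \emph{Quasiconformal Teichm\"uller Theory}, Amer. Math. Soc., 2000.
\bibitem[He]{He} M. Heins, \emph{On the Lindel\"of principle}, Ann. of Math. 61 (1955), 440--473.
\bibitem[JPR]{JPR} S. Janson, J. Peetre and R. Rochberg, \emph{Hankel forms and the Fock space}, Rev. Mat. Iberoamericana 3 (1987), 61--138.
\bibitem[KT]{KT} Y. Kusunoki and M. Taniguchi, \emph{A continuity property of holomorphic differentials under quasiconformal deformations}, Ann. Acad. Sci. Fenn. Ser. A I Math. 5 (1980), 207--226.
\bibitem[LTU]{LTU} M. Lassas, M. Taylor and G. Uhlmann, \emph{The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary}, Comm. Anal. Geom. 11 (2003), 207--221.
\bibitem[Mc]{Mc} C. McMullen, \emph{Entropy on Riemann surfaces and the Jacobians of finite covers}, Comment. Math. Helv. 88 (2013), 953--964.
\bibitem[NS]{NS} S. Nag and D. Sullivan, \emph{Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle}, Osaka J. Math. 32 (1995), 1--34.
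\bibitem[Po]{Po} Ch. Pommerenke, \emph{Uniformly perfect sets and the Poincar\'e metric}, Arch. Math. 32 (1979), 192--199.
\bibitem[SN]{SN} L. Sario and M. Nakai, \emph{Classification Theory of Riemann Surfaces}, Springer, 1970.
\bibitem[SS]{SS} E. Schippers and W. Staubach, \emph{Scattering theory on Riemann surfaces II: the scattering matrix and generalized period mappings}, arXiv:2506.08166.
\end{thebibliography}

\end{document}
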